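\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\pr}{\mathsf{price}}
\newcommand{\bal}{\mathsf{bal}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\ex}{\mathsf{ex}}
\newcommand{\tm}{\mathsf{tm}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}

\title{A $(7/6+\eps)$-Approximation Algorithm for 2-Vertex-Connectivity\\ via Local Search with Priced Cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The 2-Vertex-Connected Spanning Subgraph problem (2-VCSS) asks for a 2-vertex-connected spanning subgraph of a given graph with as few edges as possible. The best known approximation ratio is $\frac97+\eps$, which follows from recent work of Jabal Ameli and of Noguchi and Terao. We give a deterministic algorithm with ratio $\frac76+\eps$ on arbitrary graphs. It is a local search that may violate a connectivity constraint at a price, and the price decreases very slowly with the size of the set that is cut off.
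\end{abstract}

\section{Introduction}
A network survives the failure of any single node if and only if it is 2-vertex-connected (2VC). In the 2-Vertex-Connected Spanning Subgraph problem (2-VCSS), the input is a 2VC graph $G$, and we seek a 2VC spanning subgraph with the fewest edges. The problem contains the Hamiltonian cycle problem and is APX-hard~\cite{CL}.

Khuller and Vishkin~\cite{KV} obtained the ratio $5/3$. It was lowered to $3/2$ by Garg, Vempala, and Singla~\cite{GVS} (see also~\cite{CT}), to $10/7$ by Heeger and Vygen~\cite{HV}, and to $4/3$ by Bosch-Calvo, Grandoni, and Jabal Ameli~\cite{BGJ}. Cycle-restricted 2-edge-covers led to $\frac{95}{72}+\eps$~\cite{KN} and then to $\frac{21}{16}+\eps$, due to Jabal Ameli, Kobayashi, and Noguchi~\cite{JKN}. Most recently, Jabal Ameli~\cite{J} obtained $\frac{13}{10}+\eps$. Combined with the PTAS of Noguchi and Terao~\cite{NT} for 2-matchings without triangles and squares, his analysis gives $\frac97+\eps$. Our main result is the following.

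\begin{theorem}\label{thm:main}
For every constant $\eps>0$, 2-VCSS admits a deterministic polynomial-time $\big(\frac76+\eps\big)$-approximation algorithm.
\end{theorem}

\paragraph*{Technical Challenges and Key Ideas}
The algorithms in~\cite{BGJ,KN,JKN,J} compute a small 2-edge-cover and then augment it. We use local search instead, and compare a local optimum directly with an optimal solution $O$. The starting point of our analysis is an idea of Noguchi and Terao~\cite{NT}: move the local optimum toward $O$ by rounds of neutral exchanges, and pull any improving exchange back to the original solution. Three difficulties arise for 2-VCSS.

First, the pull-back needs a local objective, and 2-vertex-connectivity is not a local property. We therefore allow sets with at most one neighbor, and charge a price that vanishes for large sets. A reduction to graphs without small separators between large parts makes the remaining violations cheap to repair (Sections~\ref{sec:prelim} and~\ref{sec:initial}).

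Second, we need a structural bound for solutions that admit no further exchange. We use a credit argument, but unlike in~\cite{BGJ,JKN}, the credits are supplied by the edges of $O$. Rotations in the style of P\'osa~\cite{Posa} give the ratio $\frac76$ in all parts that have a positive slack relative to $O$ or can be rearranged freely (Section~\ref{sec:pieces}).

Third, many short ears may hang from one cut vertex of high degree. The price prevents us from moving them, and each may lack one credit. Because the price changes slowly, however, it does not prevent an exchange that saves a whole edge. We use such exchanges to collect one more credit for each ear (Section~\ref{sec:credit}).

\paragraph*{Related Work}
For the edge-connectivity version, a line of work including~\cite{SV,GGA,BGGHAL} has reached the ratio $\frac{59}{48}+\eps$~\cite{J,NT}. Local search for triangle-free 2-matchings was analyzed in~\cite{BGA}. Our reduction is in the spirit of the structured graphs of~\cite{GGA,BGJ} and of the unbreakable graphs used in parameterized algorithms~\cite{CCHPP}. Exchanges along paths of bridges, which resemble our rotations, appear in~\cite{J}.

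\section{Preliminaries}\label{sec:prelim}
Graphs are simple, and a 2VC graph has at least three vertices. We identify edge sets with subgraphs. For an edge set $H$ and a vertex set $X$, let $H[X]$ be the set of edges with both ends in $X$, let $H(X)$ be the set of edges with at least one end in $X$, and let $H-X=H\setminus H(X)$. The set of neighbors of $X$ outside $X$ is $N_H(X)$. The function $|N_H(\cdot)|$ is submodular.

We fix $0<\eps<1/10$ and put $q=\lceil 2/\eps\rceil$ and $L=q^3+1$. Constants hidden in $O(\cdot)$ are absolute, so it suffices to prove the ratio $\frac76+O(\eps)$.

\subsection{Rooted Instances}
A \emph{rooted instance} $(G,U)$ consists of a 2VC graph $G=(V,E)$ and a set $U\subseteq V$ with $|V\setminus U|\ge2$. The vertices outside $U$ are \emph{roots}. A nonempty set $Z\subseteq U$ is \emph{deficient} in $H$ if $|N_H(Z)|\le1$. A set is \emph{anchored} in $H$ if none of its subsets is deficient. We often use the following observation.
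\begin{equation}\label{eq:strip}
\text{If $X$ is anchored and $Z$ is deficient in $H$, then $Z\setminus X$ is nonempty and deficient in $H-X$.}
\end{equation}
A \emph{leaf} is a minimal deficient set. A leaf $Z$ is connected. If it has a neighbor $p$, called its \emph{base}, then $H[Z+p]$ is 2VC or a single edge.

A \emph{solution} of $(G,U)$ is a set $H\subseteq E(U)$ in which $U$ is anchored. Let $\opt(G,U)$ be the minimum size of a solution. Every solution has at least $|U|$ edges. By ear decomposition, every minimal solution has at most $2|U|$ edges.

\begin{definition}[unbreakable instance]
The instance $(G,U)$ is \emph{unbreakable} if every set $Z\subseteq U$ that is connected in $G$ and has at least $L$ vertices satisfies $|N_G(Z)|>q$ or $N_G(Z)\supseteq N_G(U)$.
\end{definition}

\begin{lemma}\label{lem:red}
An $\alpha$-approximation for unbreakable instances, where $\alpha\le2$, gives an $(\alpha+\eps)$-approximation for 2-VCSS.
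\end{lemma}
\begin{proof}
If $|V|\le L+2$, use exhaustive search. Otherwise call $U$ a \emph{candidate} if $|U|\ge L$, $|V\setminus U|\ge2$, $|N_G(U)|\le q$, and both $G[U]$ and $G-U$ are connected. A candidate exists, because every vertex $v$ has a neighbor $w$ that is not a cut vertex of $G-v$, and we can take $U=V\setminus\{v,w\}$. Find a smallest candidate $U$ by enumerating its neighborhood.

Then $(G,U)$ is unbreakable. Indeed, let $Z\subseteq U$ be connected with $|Z|\ge L$ and $|N_G(Z)|\le q$. Let $Z^+$ be the complement of the component of $G-Z$ that contains the roots. It is a candidate with $N_G(Z^+)\subseteq N_G(Z)$, so $Z^+=U$.

Compute a solution $S_1$ of $(G,U)$. Contract $U$ to a vertex $u^*$, which gives a 2VC graph $G'$, and recursively compute a solution $S_2$ of 2-VCSS in $G'$. For each $z\in N_G(U)$, add at most $q$ edges of $E(U)$ to $S_1$ so that $S_1-z$ connects $(U\cup N_G(U))-z$. Then $S_1\cup(S_2-u^*)$ is 2VC. If we delete a vertex of $U$, then $S_2-u^*$ is connected and the rest of $U$ still reaches it. If we delete any other vertex, then $S_1$ can play the role of $u^*$.

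Let $O$ be optimal for $G$. Then $O(U)$ is a solution of $(G,U)$. The graph $O-U$ has at most $q$ components. Connecting them in $G-U$ and adding all edges at $u^*$ gives a solution for $G'$. Thus $\opt(G,U)+\opt(G')\le\opt(G)+2q$. Each level of the recursion loses at most $q^2+4q\le2q^2$ edges and removes at least $q^3$ vertices, so the total loss is at most $\eps|V|$.
\end{proof}

It therefore suffices to prove the following lemma.

\begin{lemma}\label{lem:main}
Given an unbreakable instance $(G,U)$ with $n=|U|$, one can compute in polynomial time a solution of size at most $\frac76\opt(G,U)+O(\eps n)$.
\end{lemma}

From now on $(G,U)$ is unbreakable, and $n$ exceeds any constant that we need.

\subsection{Networks and Pieces}
A \emph{network} with \emph{interior} $X\neq\emptyset$ and \emph{terminals} $a,b$ is an edge set $C=C(X)$ in which $X$ is anchored and $N_C(X)=\{a,b\}$. Equivalently, $C+ab$ is 2VC. It is a \emph{piece} if $C[X]$ is connected. It is \emph{irredundant} if deleting any edge creates a deficient subset of $X$. We also refer to a piece by its interior.

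The blocks of a piece form a path from $a$ to $b$. From now on, \emph{block} means a 2VC block; the other blocks are \emph{bridges}. A block has two \emph{ends} $s,t$, each of which is a cut vertex or a terminal. Its other vertices are \emph{inner}. Deleting the bridges splits the piece into \emph{nodes}. A node is either a single vertex, in which case it is \emph{trivial}, or a sequence of blocks.

In an irredundant piece, $st$ is not an edge of the block. By Tutte's decomposition~\cite{Tutte}, the block is of one of two types.
\begin{itemize}
\item It is \emph{parallel}: it is the union of at least two pieces with terminals $s,t$. Its \emph{joints} are $s$ and $t$.
\item It is \emph{complex}: it arises from a 3-connected graph containing the edge $st$ by deleting $st$ and replacing every other edge by one or more pieces. (An edge that is not replaced would be redundant.) Its \emph{joints} are the vertices of this graph, of which there are at least four.
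\end{itemize}
The pieces occurring in these descriptions are the \emph{children} of the given piece. The children of a network with disconnected interior are its components. \emph{Descendants} are defined recursively. Deleting a descendant from a network leaves a network with the same terminals.

\section{Construction of an Initial Solution}\label{sec:initial}
We first define the objective and the algorithm. We then show that, in the analysis, ties can be broken toward an optimal solution.

\subsection{Prices and Local Search}
Put $P=4L$. Choose an integer $\tau\ge(\log_2(4/\eps)+1)/\eps$ such that $M=2^{P\tau}$ satisfies $\sqrt M\ge P/\eps$. Put $K=\lceil PM^2/\eps\rceil$ and $\rho=5KM$. Define
\[
f(s)=\max\Big\{0,\;P-\frac{\lfloor\log_2 s\rfloor}{\tau}\Big\},\qquad
g(s)=\begin{cases}\infty&\text{if } s\le5K,\\ f(\lceil s/(5K)\rceil)&\text{otherwise.}\end{cases}
\]
Both functions are non-increasing. The function $f$ vanishes from $M$ on, and $g$ vanishes from $\rho$ on. Moreover, $f(s)\ge P/2$ for $s\le\sqrt M$, and
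\begin{equation}\label{eq:slow}
f(s')\le f(s)+\eps\ \text{ if } s'\ge\eps s/4,\qquad g(s')\le g(s)+\eps\ \text{ if } s'\ge\eps s/2\text{ and }s'>5K.
\end{equation}
For $H\subseteq E(U)$, let $\pr(H)$ be the sum of $f(|Z|)$ over all leaves $Z$, plus the sum of $g(|Z|)$ over all components $Z$ of $(V,H)$ without roots. Let $\cost(H)=|H|+\pr(H)$. We call $H$ \emph{admissible} if its price is finite. A leaf is \emph{small} if it has at most $2K$ vertices, and \emph{priced} if it has fewer than $M$.

In an admissible $H$, the union of two small leaves has a neighbor. Hence small leaves are pairwise disjoint, by submodularity, and none contains the base of another. We also need the following fact.

\begin{lemma}\label{lem:contain}
Let $Z_0$ be a small leaf with base $p$, and let $Z$ be a deficient set with $|Z|<M$ that meets $Z_0+p$. Then $Z\supseteq Z_0$, or $Z\cup Z_0$ has no neighbor.
\end{lemma}
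\begin{proof}
If $Z\not\supseteq Z_0$, then the neighbor $z$ of $Z$ lies in $Z_0$. Since $Z_0+p-z$ is connected, we get $p\in Z$.
\end{proof}

\begin{lemma}[repair]\label{lem:repair}
Suppose that $H$ is admissible and has $\ell$ leaves with fewer than $L$ vertices. In polynomial time, one can extend $H$ to a solution by adding at most $L\ell+2\eps n$ edges.
\end{lemma}
\begin{proof}
Add at most $n/L$ edges so that every component contains a root. From now on all leaves are disjoint. While some leaf has fewer than $L$ vertices, add an edge from it to a vertex outside the leaf and its base. Each step decreases $\sum_Z\max\{0,L-|Z|\}$, so there are at most $L\ell$ steps. At most $n/L$ leaves remain.

Regard the roots as a clique, and call a block \emph{big} if it has more than $L$ vertices. Take a leaf $Z$. Let $Z^*$ be the largest deficient set that contains $Z$ and no other leaf, and let $p^*$ be its neighbor. Then $Z^*+p^*$ is a path of blocks and bridges. If $G$ has an edge from $Z$ to a vertex outside $Z^*+p^*$, add it; this decreases the number of leaves.

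Otherwise $N_G(Z)$ contains at most one root, so $|N_G(Z)|>q$ by unbreakability. Add an edge from $Z$ to its farthest neighbor along the path. This merges two big blocks, or it puts at least $q-1$ vertices into a big block for the first time. The number of big blocks is at most $n/L$ and never increases. In total we add at most $L\ell+3n/L+n/(q-1)$ edges.
\end{proof}

\paragraph*{The algorithm}
Let $\kappa$ be a constant determined below. Start with a minimal solution $F$. As long as one of the following operations decreases $\cost(F)$, apply it:
\begin{enumerate}
\item add and delete at most $\kappa$ edges in total;
\item extend $F$ by Lemma~\ref{lem:repair}.
\end{enumerate}
Finally, extend $F$ by Lemma~\ref{lem:repair} and return the result.

The cost starts at no more than $2n$ and is a multiple of $1/\tau$, so the running time is polynomial. From now on $F$ is the set before the final extension. It satisfies $|F|\le2n$ and $2L\ell\le\pr(F)\le L\ell+2\eps n$. Hence $\pr(F)\le4\eps n$, and the final extension adds at most $4\eps n$ edges. It remains to bound $|F|$.

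\subsection{Breaking Ties toward an Optimal Solution}
Fix an optimal solution $O$. It becomes 2-edge-connected when the roots are identified. By Robbins' theorem~\cite{Robbins}, we can orient it so that every nonempty subset of $U$ has an entering and a leaving edge.

Put $D=\lceil K^2/\eps\rceil$. Along each maximal directed path whose inner vertices lie in $U$ and have degree two in $O$, give the edges the weights $D,D-1,\dots,1,D,D-1,\dots$. An inner vertex at which the weight increases is \emph{special}. There are at most $n/D$ special vertices. Every edge outside $O$ has weight $4D+1$. An edge set is \emph{lighter} than another if it has fewer edges, or equally many edges and smaller weight.

We next turn the vertices of high degree into roots. A vertex of $U$ is \emph{heavy} if its degree in $F\cup O$ exceeds $\Delta$. Let each vertex of $U$ choose $\rho+1$ of its edges in $F$, or all of them if it has fewer. An edge is \emph{protected} if it is chosen by a vertex that can be reached from a heavy vertex by following at most $2\rho$ chosen edges. The ends of protected edges are \emph{protected} as well. There are at most $8n/\Delta$ heavy vertices, so we can choose the constant $\Delta$ such that at most $\eps n/K^2$ vertices and edges are protected.

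Let $S$ consist of the heavy vertices and of all leaves of $F$ that lie in a connected deficient set with fewer than $M$ vertices containing a heavy vertex. Define $\pr^\circ$ and $\cost^\circ$ like $\pr$ and $\cost$, but regard the vertices of $S$ as roots.

\begin{lemma}\label{lem:protect}
If $H$ contains all protected edges, then $\pr(H)-\pr^\circ(H)\le\pr(F)-\pr^\circ(F)$.
\end{lemma}
\begin{proof}
We must compare the prices of the leaves and components that meet $S$. Let $s\in S$, and let $z\ne s$ be a vertex or nothing. If the component of $s$ in $H-z$ lies in $U$ and has fewer than $\rho$ vertices, then it contains the component of $s$ in $F-z$, since all edges of the latter are protected. Taking $z$ to be nothing settles the components.

Now let $Z$ be a priced leaf of $H$ with base $z$, and let $s\in Z\cap S$. If $s$ is heavy, then its component in $F-z$ is deficient in $F$, so $Z$ contains a leaf of $F$ that lies in $S$. Otherwise $s$ lies in a leaf $Z_0\subseteq S$ of $F$, and $Z\supseteq Z_0$ by Lemma~\ref{lem:contain} applied in $F$. These leaves $Z$ are disjoint and $f$ is non-increasing, which proves the lemma.
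\end{proof}

In particular, $F$ has no unprotected edge with both ends outside $U\setminus S$. All distances below are measured in $(F\cup O)[U\setminus S]$, which has maximum degree at most $\Delta$.

A \emph{$c$-move} on $H\subseteq F\cup O$ adds or deletes at most $c$ unprotected edges of $F\cup O$, each with an end in $U\setminus S$. Its \emph{trace} is the set of these ends. A move is \emph{useful} if it decreases $\cost^\circ$, or if it keeps the size and $\pr^\circ$ and decreases the weight. Any move that makes $H$ lighter without increasing $\pr^\circ$ is useful. The next proof adapts the argument of~\cite{NT}.

\begin{lemma}\label{lem:stable}
For all constants $c$ and $\delta>0$, there is a constant $\kappa$ for which the following holds. There are $H\subseteq F\cup O$ and $Q\subseteq U\setminus S$ such that $|H|=|F|$, $\pr^\circ(H)=\pr^\circ(F)$, $|Q|\le\delta n$, and the trace of every useful $c$-move on $H$ meets $Q$.
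\end{lemma}
\begin{proof}
The effect of a move on $\pr^\circ$ depends only on the edges at vertices within distance $\rho$ of its trace. Put $\gamma=2c\Delta^{\rho+1}$ and $T=\lceil 2(4D+1)\gamma/\delta\rceil+1$. Start from $H_0=F$. In round $i\le T$, choose a maximal family of useful $c$-moves on $H_{i-1}$ whose traces are pairwise at distance more than $\rho$, and apply all of them to obtain $H_i$.

Suppose that some chosen move decreases $\cost^\circ$. Take this move, and recursively take every earlier move whose trace is within distance $\rho$ of the trace of a move already taken. This gives at most $(\gamma+1)^T$ moves. Apply only these moves to $F$, in their original order. Each of them sees the same edges near its trace as before, so it has the same effect. Hence $\cost^\circ$ decreases, and by Lemma~\ref{lem:protect} so does $\cost$. For $\kappa=c(\gamma+1)^T$, this contradicts the termination of the algorithm.

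Thus every chosen move keeps the size and $\pr^\circ$, and decreases the weight. The weight of $F$ is at most $2n(4D+1)$, so some round $i$ has at most $\delta n/\gamma$ moves. Take $H=H_{i-1}$, and let $Q$ be the set of vertices within distance $\rho$ of the traces of these moves.
\end{proof}

In the rest of the paper we regard $S$ as a set of roots. Thus we write $U$ for $U\setminus S$ and $\pr$ for $\pr^\circ$, and we keep the value of $n$. We work with the sets $H$ and $Q$ of Lemma~\ref{lem:stable}. The constants $c$ and $\delta$ are fixed in Section~\ref{sec:count}.

\section{Credit-Based Argument}\label{sec:credit}
Each edge $e$ of $O$ gives $\lambda(e,v)=2$ credits to its tail $v$ and $\lambda(e,v)=3$ credits to its head $v$. It holds one further credit, its \emph{unit}. Let $\lambda(X)$ be the total that the vertices of $X$ receive. Every vertex of $U$ receives at least five credits. Each edge of $H$ will cost five credits.

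Let $C$ be a piece with interior $X$ and terminals $a,b$. A \emph{terminal edge} is an edge of $O$ between $X$ and $\{a,b\}$. The \emph{balance} of $C$ is
\[
\bal(C)=\lambda(X)+|O[X]|+\sum_{\substack{e\text{ terminal edge,}\\ v\text{ its terminal}}}\lambda(e,v)-5|C|.
\]
Let $\bal_a(C)$ be defined in the same way, except that terminal edges at $b$ are left out of the sum, and each terminal edge at $a$ also contributes its unit.

\begin{definition}
Let $C$ be a piece with interior $X$ and terminals $a,b$.
\begin{itemize}
\item $C$ is \emph{elementary} if $|X|=1$ and $C=O(X)$. In this case $\bal(C)=0$.
\item $C$ is \emph{fair} if it is elementary or $\bal(C)\ge1$.
\item $C$ is \emph{good} if it is fair and, whenever it has exactly one terminal edge and the head of this edge is a terminal, $\bal(C)\ge2$.
\item A \emph{variant} of $C$ is a lighter piece with interior $X$, arbitrary terminals, and edges in $C\cup O$.
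\item $C$ is \emph{tight at $a$} if no variant has $b$ as a terminal.
\item $C$ is \emph{switchable} if it has no terminal edge, $\bal(C)\ge0$, and every vertex of $N_O(X)$ is a terminal of some variant.
\end{itemize}
\end{definition}

The following lemma is proved in Section~\ref{sec:pieces}.

\begin{lemma}\label{lem:piece}
Let $C$ be an irredundant piece with terminals $a,b$ and no special vertex in its interior. Suppose that the children having $a$ as a terminal are fair, and that all other children are good. Then $\bal(C)\ge-5$, and the following hold.
\begin{enumerate}[label=(\alph*)]
\item If $C$ is tight at $a$ and at $b$, then it is fair or switchable. If moreover all children are good, then it is good or switchable.
\item If $C$ is tight at $a$ and is not fair, then $\bal_a(C)\ge-1$.
\end{enumerate}
\end{lemma}

\subsection{Decomposition into Pieces and Leaves}
Let $\Lambda$ be the union of the small leaves of $H$, and let $\Pi$ be the set of their bases. Since $\pr(H)\le4\eps n$, the number of small leaves is at most $8\eps n/P+n/\sqrt M=O(\eps n/P)$.

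Start with $R=\emptyset$. While $U\setminus(\Lambda\cup\Pi\cup R)$ contains a connected set with more than $K$ vertices and at most two neighbors, take a minimal such set, and add its neighbors and one of its vertices to $R$. The sets taken are disjoint, so $|R|\le3n/K$.

Put $U_0=U\setminus(\Lambda\cup\Pi\cup R)$. This set is anchored in $H$. Two connected subsets of $U_0$ with two neighbors each that meet or are adjacent have a union with two neighbors. Hence the maximal such sets are disjoint and nonadjacent. We call them the \emph{maximal pieces}; each has at most $K$ vertices. An edge of $H$ is a \emph{core edge} if it has no end in $\Lambda$ or in a maximal piece. By maximality, deleting a maximal piece or a core edge leaves the rest of $U_0$ anchored.

A maximal piece or core edge is \emph{critical} if its deletion
\begin{enumerate}[label=(\roman*)]
\item increases the number of components, when all roots are identified, or
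\item creates a deficient set that has fewer than $M$ vertices and is disjoint from $\Lambda$.
\end{enumerate}

\begin{lemma}\label{lem:critical}
There are $O(\eps n/P)$ critical pieces and edges.
\end{lemma}
\begin{proof}
Identify the roots, delete $\Lambda$, and regard each maximal piece as an edge. Objects of type~(i) are bridges of this graph. By the maximality of the pieces, a 2-edge-connected component with no root and no vertex of $R\cup\Pi$ is incident to at least three bridges. So there are at most $2(|R|+|\Pi|+1)$ objects of type~(i).

Consider an object of type~(ii) but not of type~(i). A connected deficient set as in~(ii) avoids $\Pi$, by Lemma~\ref{lem:contain} and admissibility. It therefore contains some $r\in R$. For each $z\ne r$, the graph $H-z$ has a tree through $r$ with at most $M$ vertices that has exactly $M$ vertices, or meets $\Lambda$, or contains a root. Fix one such tree $T_0$ in $H$, and one in $H-z$ for each $z\in T_0-r$. The object must meet one of these trees. This gives at most $2M^2|R|$ further objects.
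\end{proof}

A maximal piece or small leaf is \emph{spoiled} if it contains a special or protected vertex, or if it is within distance $12K/\eps+1$ of $Q$. All moves that we construct for unspoiled pieces and leaves have traces within this distance, so none of them is useful.

For example, a component without roots that contains an unspoiled piece or leaf has more than $12K/\eps$ vertices. Otherwise, adding an edge of $O$ that leaves it would save a price of at least $P/2$. Similarly, deleting a non-critical core edge does not increase the price. So every core edge is critical, protected, or incident to $Q$.

\subsection{The Maximal Pieces}\label{sec:bulk}
We use the following procedure both here and for leaves. Consider an irredundant network in which possibly one terminal is marked as $p$. A descendant is \emph{idle} if it is switchable and no edge of $O$ joins it to another vertex of the network, except possibly $p$. To \emph{peel} the network, delete idle descendants one after another for as long as possible. The result is an irredundant network. Peeling is only a device of the analysis, and the peeled pieces keep their edges in $H$.

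A \emph{relocation} replaces a descendant of the peeled network by a variant that has, as one of its terminals, a vertex of the peeled network other than $p$. By the definition of idle pieces, neither terminal of a variant lies in a peeled piece.

Suppose that there is no relocation. Then every descendant is tight at each terminal whose opposite terminal is not $p$. No descendant is switchable, since it would be idle or would have a relocation. By Lemma~\ref{lem:piece} and induction,
\begin{equation}\label{eq:good}
\text{every descendant of the peeled network that does not have $p$ as a terminal is good.}
\end{equation}

We will divide most of $U$ into sets called \emph{cells}, each with a number $h$ of edges assigned to it. Vertices in no cell are \emph{fixed}. For a union $Y$ of cells, let $h(Y)$ be the number of assigned edges. Let $\val(Y)$ be $\lambda(Y)-5h(Y)$, plus the units of $O[Y]$, plus $\lambda(e,v)+1$ for each edge $e\in O$ between $Y$ and a fixed vertex $v$. Each unspoiled maximal piece $X$ is a cell with $h(X)=|H(X)|$. Its terminals are fixed.

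\begin{lemma}\label{lem:bulk}
An unspoiled maximal piece $X$ has $\val(X)\ge-5$. If it is not critical, then $\val(X)\ge0$.
\end{lemma}
\begin{proof}
Let $a,b$ be the terminals; no terminal is marked. Suppose that we delete a redundant edge, or that we peel and apply a relocation. Afterwards $X$ is anchored and $X\cup\{a,b\}$ is connected, so components can only merge. Moreover, a subset $X_0\subseteq X$ still carries a network with terminals $a,b$, and $X\setminus X_0$ is anchored.

Let $Z$ be a priced leaf of the new graph. By~\eqref{eq:strip}, $Z\setminus X$ is nonempty. If it contains no terminal, it is deficient in $H$. Otherwise $Z\cup X$ is deficient in $H$, because the network on $X_0$ contains an $a$--$b$ path. In both cases $Z\setminus X$ contains a small leaf of $H$. So the price does not increase, and the move would be useful. Hence $H(X)$ is irredundant, there is no relocation, and \eqref{eq:good} holds.

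Peeled pieces have no terminal edges and have nonnegative balance. If the peeled network has several components, all of them are good, and we are done. Otherwise it is a single piece $C$, and $\bal(C)\ge-5$ by Lemma~\ref{lem:piece}.

Suppose that $X$ is not critical. Replace $C$ by a variant that keeps one terminal. No component is split. By~\eqref{eq:strip} and Lemma~\ref{lem:contain}, each priced leaf of the new graph contains a small leaf of $H$. This move would be useful too. So $C$ is tight at both terminals, and $\bal(C)\ge0$ by Lemma~\ref{lem:piece}(a).
\end{proof}

\subsection{The Small Leaves}
\begin{lemma}\label{lem:leaf}
An unspoiled small leaf $Z$ with base $p$ can be partitioned into cells $Y_1,\dots,Y_m,W$ with $\sum_ih(Y_i)+h(W)=|H(Z)|$ as follows.
\begin{enumerate}[label=(\alph*)]
\item The \emph{rest} $W$ satisfies $|W|\ge\eps|Z|$ and $\val(W)\ge-10\eps|Z|-11$. A set of $h(W)$ edges makes $W+p$ a 2VC graph or a single edge.
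\item Each \emph{ear} $Y_i$ has two \emph{forms}. Each form is a piece with interior $Y_i$ and at most $h(Y_i)$ edges, whose terminals are $p$ and one more vertex, the \emph{anchor}. The anchor of the \emph{old} form lies in $W$ or in a later ear. The anchor of the \emph{new} form lies outside $Z+p$ or in an earlier ear, and the new form contains an edge $e(Y_i)\in O$ to its anchor.
\item $\val(Y_i)\ge-1$, even if $e(Y_i)$ contributes only its share of $\lambda(Y_i)$.
\end{enumerate}
All edges used belong to $H\cup O$.
\end{lemma}
\begin{proof}
Fix an edge $pu\in H$ with $u\in Z$. We maintain a set $W\ni u$, initially $Z$, and a 2VC graph or single edge on $W+p$ that contains $pu$. Unless $W=\{u\}$, in which case we stop, removing $pu$ gives a network with terminals $u$ and $p$, where $p$ is marked. The vertices of $Z\setminus W$ are in ears, which we keep in their new forms. The following steps only make the edge set lighter.

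First observe that we can never reach an edge set that is lighter than $H(Z)$, in which $Z$ is anchored and $Z+p$ is connected. Such a change only merges components. Let $Z'$ be a priced leaf after the change. If $p\notin Z'$, then $Z'\setminus Z$ is deficient in $H$ and contains another leaf of $H$. If $p\in Z'$, then the base of $Z'$ is not in $Z$, since otherwise $Z'\cup Z$ would have no neighbor in $H$; hence $Z'\supseteq Z$. So the price does not increase, and the move would be useful. We call such a change an \emph{opening}.

Delete redundant edges of the network and peel it. If there is a relocation with both terminals in $W+p$, apply it, restore the peeled pieces, and start again. A relocation with a terminal outside $W+p$ would be an opening. So we eventually reach a state with no relocation, and \eqref{eq:good} holds.

If all descendants of the peeled network are fair, we stop. By Lemma~\ref{lem:piece}, the balances of its components sum to at least $-5$. Paying for $pu$ gives $\val(W)\ge-10$.

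Otherwise take a minimal descendant $C$ that is not fair. One of its terminals is $p$. It is tight at $p$ and is not switchable. By Lemma~\ref{lem:piece}, $\bal_p(C)\ge-1$, and $C$ has a variant with terminals $p$ and $y$. Since there is no relocation, $y\notin W+p$.

Replace $C$ by this variant and restore the peeled pieces. If $W$ is still connected, this is an opening. So the interior of $C$, together with the peeled pieces attached to it directly or indirectly, forms a component $Y\ne W$. The graph on $(W\setminus Y)+p$ is still 2VC or a single edge. The edges at $Y$ before and after the replacement are its old and new forms. Let $h(Y)$ be the size of the old form. Peeled pieces have nonnegative balance, so (c) holds.

If $|W\setminus Y|\ge\eps|Z|$, make $Y$ the next ear, remove it from $W$, and continue. Otherwise undo the replacement and stop. In the latter case, the graph on $(W\setminus Y)+p$ has no redundant edge other than possibly $pu$. It thus has at most $2(\eps|Z|+1)$ edges, and (a) follows.

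It remains to check that no step decreased the number of edges. Replace $H(Z)$ by the final edges of $W$ and the new forms. Components only merge. By~\eqref{eq:strip} and Lemma~\ref{lem:contain}, each priced leaf now contains $W$ or another leaf of $H$. By~\eqref{eq:slow}, the price increases by at most $\eps<1$. Saving an edge would therefore be useful.
\end{proof}

\subsection{Families of Cells}\label{sec:count}
The cells are the unspoiled maximal pieces and the ears and rests of Lemma~\ref{lem:leaf}. Pieces and rests are called \emph{centers}. We now group the cells into families of bounded size in which almost every ear obtains one more credit. Put $D_1=\lceil K^2\Delta/\eps\rceil$.

\paragraph*{Step 1: choosing forms}
Give every ear its new form, and draw an arc from the ear to the cell containing its anchor, if there is one. Each component of this digraph has at most one cycle. A \emph{twin cycle} consists of two ears $Y,Y'$ in new form with $e(Y)=e(Y')$. A component containing such a cycle is a \emph{twin component}.

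Order all ears consistently with their order in each leaf. While some component with fewer than $D_1$ cells has a cycle that is not a twin cycle, take the last ear on the cycle. It is in its new form; switch it to its old form and redirect its arc. Each ear is switched at most once, and components only merge. The cell set of a component at the time of a switch is a \emph{cluster}. The maximal clusters are disjoint, and each is connected by arcs at the end.

\paragraph*{Step 2: connecting twin components}
Choose a maximal set of \emph{extra edges} of $O$ that form a forest on the components, subject to each tree containing at most one component that is not twin.

Let $\cG$ be the graph on the cells given by the final arcs, the edges $e(Y)$, and the extra edges. We regard an arc as an edge of the form to its anchor. Each component of $\cG$ contains at most one center. A component of $\cG$ is \emph{sealed} if it consists of twin components only. By maximality, no edge of $O$ joins a sealed component to another cell.

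Each twin cycle makes two edges $e(Y)$ coincide, and there are no other coincidences. So in each unsealed component of $\cG$, the number of distinct edges $e(Y)$ and extra edges is at least the number of ears.

\paragraph*{Step 3: cutting}
Mark one cell on each remaining cycle of arcs that is not a twin cycle. This marks at most $n/D_1$ cells.

Now contract the maximal clusters in $\cG$. For a switched ear, $e(Y)$ lies inside a cluster, so each component of the contracted graph has at most one cycle. Deleting at most $2n/D_1^2$ of its vertices leaves components with at most $D_1^2$ vertices. Mark the cells in the deleted vertices too.

\emph{Discard} each maximal piece and each entire leaf that contains a marked cell; its vertices become fixed. At most $3n/D_1$ pieces and leaves are discarded. The components of $\cG$ on the remaining cells are the \emph{families}. Each has at most $D_1^3$ cells, and we identify it with its vertex set.

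Every move in this section changes a number of edges bounded in terms of $K$, $\Delta$, and $D_1$. Let $c$ be this bound. Then choose $\delta$ so small that at most $\eps n/(K^2\Delta)$ vertices are within distance $12K/\eps+1$ of $Q$. This determines $\kappa$.

Call a center \emph{costly} if it is a rest or a critical piece. There are $O(\eps n/P)$ costly centers.

\begin{lemma}\label{lem:replace}
Let $\cF$ be a family with $m$ cells. Then $h(\cF)\le|O(\cF)|+2\eps m$, up to an additional $4P+2$ if $\cF$ has a costly center.
\end{lemma}
\begin{proof}
Call a small leaf \emph{involved} if it meets $\cF$, and let $\cS$ be the set of ears of involved leaves that are not in $\cF$. Obtain $H_0$ from $H$ by replacing each involved leaf by its rest, and then deleting the center of $\cF$, if there is one. No edge of $\cG$ joins $\cS$ to $\cF$.

\begin{claim}
There is a set of at most $h(\cS)$ edges, each with an end in $\cS$ and no end in $\cF$, in which the union of the ears of $\cS$ is anchored.
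\end{claim}
\begin{proof}
Take the forms chosen in Step~1, and consider the components that they induce on $\cS$. Call a component \emph{floating} if all its anchors lie inside it. A floating component contains a cycle of arcs. This is a twin cycle, since every other cycle meets a discarded leaf. Two of its forms share an edge, so the component has one edge to spare.

If some edge of $\cG$ leaves the component, add that edge. If this merges two floating components, the result is still regarded as floating and still has a spare edge. If no edge of $\cG$ leaves the component, it is sealed. Then it has at least two fixed neighbors in $O$, and we add an edge of $O$ to one that differs from the base of one of its ears. In the end, every component has two distinct neighbors outside $\cS$.

Suppose that a subset is deficient. If its neighbor is not in an ear of $\cS$, or does not exist, then the subset is a union of components, which is impossible. If its neighbor is in an ear $Y\in\cS$, then the subset lies in $Y$, because every other ear is connected to its base. This is impossible because the form of $Y$ is a piece.
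\end{proof}

Add these edges and $O(\cF)$ to $H_0$. The resulting graph $H'$ has at most $|H|-h(\cF)+|O(\cF)|$ edges. The set $\cF$ is anchored in $H'$, and $\cS$ is anchored in $H'-\cF$. So by~\eqref{eq:strip}, every deficient set of $H'$ contains a deficient set of $H_0$, and every component of $H'$ contains a component of $H_0$.

A costly center has at most two neighbors; call them \emph{exposed}. Consider a component of $H_0$ with no root and no exposed vertex. If it differs from a component of $H$, then it comes from one with $s>12K/\eps$ vertices and retains at least $\eps s-K>\max\{\eps s/2,5K\}$ of them. By~\eqref{eq:slow}, these components increase the price by at most $\eps m$. If a component containing an exposed vertex has at most $5K$ vertices in $H'$, add an edge of $O$ that leaves it. At most two such edges make $H'$ admissible, and the components with exposed vertices have total price at most $2P$.

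Now take a priced leaf of $H'$ with no exposed vertex, and a deficient set $Z$ of $H_0$ inside it. If $Z$ meets the rest or the base of an involved leaf, then it contains that rest, by Lemma~\ref{lem:contain}. Otherwise $Z$ is deficient in $H$, or in $H$ minus a non-critical piece, and it contains a small leaf of $H$ that is not involved. By~\eqref{eq:slow}, these leaves increase the price by at most $\eps m$. The leaves with exposed vertices have total price at most $2P$.

Since the move from $H$ to $H'$ is not useful, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Each piece or small leaf has $O(K^2)$ edges. So the spoiled and discarded pieces and leaves have $O(\eps n)$ edges in total. There are also $O(\eps n)$ core edges. Hence
\[
|F|=|H|\le\sum_\cF h(\cF)+O(\eps n),
\]
where the sum runs over the families. By Lemma~\ref{lem:replace},
\begin{equation}\label{eq:slack}
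\sum_\cF\big(|O(\cF)|-h(\cF)\big)\ge-O(\eps n).
\end{equation}

We next show that
\begin{equation}\label{eq:val}
\sum_\cF\val(\cF)\ge-O(\eps n).
\end{equation}
If a family is an entire sealed component of $\cG$, then $\val(\cF)=6|O(\cF)|-5h(\cF)$. This is at least $-10\eps m$ by Lemma~\ref{lem:replace}, where $m$ is the number of its cells.

For the other families, Lemmas~\ref{lem:bulk} and~\ref{lem:leaf} show that the centers contribute at least $-O(\eps n)$ in total, and that each ear contributes at least $-1$. Each edge $e(Y)$ and each extra edge that is not incident to a discarded cell lies inside a family or ends at a fixed vertex. It therefore adds at least one credit that has not been counted. By Step~2, these edges compensate for all ears, with at most one exception for each edge of $O$ at a discarded cell and for each sealed component containing a discarded cell. There are $O(K\Delta n/D_1)=O(\eps n)$ exceptions. This proves~\eqref{eq:val}.

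Finally, add \eqref{eq:slack} and \eqref{eq:val}. An edge of $O$ that meets only one family contributes at most $6+1=7$. An edge between two families contributes $(2+1)+(3+1)=7$. Each assigned edge contributes $-6$. Thus
\[
6\sum_\cF h(\cF)\le7|O|+O(\eps n).
\]
The final extension adds at most $4\eps n$ edges to $F$, which proves the lemma.
\end{proof}

Since $\opt(G,U)\ge n$, Theorem~\ref{thm:main} follows from Lemmas~\ref{lem:red} and~\ref{lem:main}.

\section{The Balance of a Piece (Proof of Lemma~\ref{lem:piece})}\label{sec:pieces}
Let $C$ be as in Lemma~\ref{lem:piece}, with interior $X$. We repeatedly use that every nonempty subset of $X$ has at least two neighbors in $O$.

Suppose for now that $C$ has a bridge. Its nodes are, in order, $A\ni a$, the \emph{middle nodes} $J_1,\dots,J_k$, and $B\ni b$. The \emph{excess} of a middle node is
\[
\ex(J)=\lambda(V(J))+|O[V(J)]|-5|E(J)|-5.
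\]
For the node $B$, put
\[
\tm(B)=\lambda(V(B)-b)+|O[V(B)-b]|+\sum_e\lambda(e,b)-5|E(B)|,
\]
where $e$ ranges over the edges of $O$ between $b$ and $V(B)-b$. Define $\tm(A)$ in the same way. There are $k+1$ bridges, so
\begin{equation}\label{eq:chain}
\bal(C)+5=\sum_{i=1}^k\ex(J_i)+\tm(A)+\tm(B)+\sum_{\substack{e\in O(X)\text{ joining}\\ \text{two different nodes}}}w(e).
\end{equation}
Here $w(e)=\lambda(e,v)$ if $e$ is a terminal edge at the terminal $v$, and $w(e)=1$ otherwise.

A middle node is \emph{regular} if it is a vertex of degree two in $O$, or a single block that no edge of $O$ leaves from either of its ends. A nontrivial node $B$ is \emph{regular} if it is a single block that no edge of $O$ leaves from its end other than $b$. All other middle nodes and nontrivial nodes $B$ are \emph{rich}. The same terms apply to $A$.

\subsection{Nodes}
An edge of $O$ at a joint $v$ is \emph{loose} at $v$ unless it is a terminal edge of a child with terminal $v$. Let $x(v)$ be $d_O(v)-2$, plus the number of loose edges with tail $v$, plus twice the number of loose edges with head $v$. Let $\beta$ be the total balance of the children in a nontrivial node. Each terminal edge of a child leaves its unit to its joint, so
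\begin{equation}\label{eq:node}
\ex(J)+5\ \ge\ \sum_{v\text{ joint}}\big(2+x(v)\big)+\beta .
\end{equation}
The same bound holds for $\tm(B)$, with the joint $b$ omitted. An edge of $O$ inside the node whose ends lie in no common block adds at least one more credit.

If $C$ has no bridge, the same count bounds $\bal(C)$, with both terminals omitted. In that case $C$ has a joint in $X$, so $\bal(C)\ge2$ and $C$ is good. We may therefore keep assuming that $C$ has a bridge.

We will also use the following fact.
\begin{itemize}
\item[(F)] In a parallel block whose children are all elementary, each end in $X$ has degree at least three in $O$.
\end{itemize}
Otherwise that end and the children would have only one neighbor in $O$.

\begin{lemma}\label{lem:node}
\begin{enumerate}[label=(\alph*)]
\item A middle node has excess at least $0$, and a rich one has excess at least $2$. A single block that two edges of $O$ leave from its ends has excess at least $3$. A middle node with two blocks has excess at least $4$, and one with more blocks has excess at least $6$.
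\item Let $B$ be nontrivial with fair children. Then $\tm(B)\ge3$. If $B$ is rich, or $b$ has no neighbor in $B$ in $O$, then $\tm(B)\ge4$. If $B$ is not a single parallel block, then $\tm(B)\ge6$.
\item Let $B$ be nontrivial with good children. Suppose that exactly one edge of $O$ joins $b$ to $V(B)-b$, and that its head is $b$. Then $\tm(B)\ge4$, and $\tm(B)\ge5$ if $B$ is rich.
\end{enumerate}
Statements (b) and (c) also hold for $A$.
\end{lemma}
\begin{proof}
(a) All children in a middle node are good. The claims are immediate for a trivial node and for a single complex block. Consider a parallel block with ends $s,t$, and put $\xi=x(s)+x(t)+\beta$, so that the excess is at least $\xi-1$. By (F), $\xi\ge1$.

Suppose that an edge leaves the block from $s$ and that $\xi\le2$. By (F), $\beta\ge1$, so $x(s)=\beta=1$ and $x(t)=0$. Thus both ends have degree two, the loose edge has tail $s$, and exactly one child is not elementary. The elementary child is directed from $t$ to $s$. The only terminal edge of the other child then has head $t$, so $\beta\ge2$, a contradiction.

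Suppose that two edges leave the block from its ends and that $\xi\le3$. By (F), $\beta=1$ and $x(s)+x(t)=2$. Then each end has degree two and is the tail of a loose edge. So no child is elementary, which contradicts $\beta=1$.

Now let the node have several blocks. By (F), each block adds at least one credit to the two credits per end, through its children, its first end, or its inner joints. This settles all cases except that of two parallel blocks with $\sum_vx(v)+\beta=2$. In that case (F) shows that each block has exactly one non-elementary child and that all $x(v)$ vanish. The elementary children form a directed path through the three joints. The edge of $O$ entering the start of this path is the only terminal edge of a child. So $\beta\ge3$, a contradiction.

(b) For a single parallel block with ends $v$ and $b$, we have $\tm(B)\ge2+x(v)+\beta\ge3$ by (F). An edge leaving from $v$ adds at least one. If $b$ has no neighbor in $B$ in $O$, then no child is elementary and $\beta\ge2$. A complex block has at least three joints other than $b$. If there are several blocks, each contributes at least three.

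(c) We may assume that $B$ is a parallel block with ends $v$ and $b$. If no child is elementary, then $\beta\ge2$. Otherwise exactly one child is elementary, and it is directed from $v$ to $b$. Consider an edge with head $v$. If it is loose, then $\tm(B)\ge2+2+1$. Otherwise it is a terminal edge of a child. Either this child has balance at least two, or $d_O(v)\ge3$. In each remaining case $\tm(B)\ge4$, and an edge leaving from $v$ adds one.
\end{proof}

\subsection{One Foreign End}
The end of $C$ at $a$ is \emph{foreign} if $A=\{a\}$ and the first bridge is not in $O$. In this subsection, assume that it is foreign, that $C$ is tight at $a$, and that $k\ge1$.

Put $J_{k+1}=B$, and refer to $J_i$ simply as node $i$. A \emph{link} is an edge of $O$ between two of the nodes $1,\dots,k+1$. We write $i\sim j$ if a link joins nodes $i$ and $j$. Let $\mu$ be the number of links plus $\sum_{i\le k}\ex(J_i)$.

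An \emph{arrangement} is an ordering of the nodes, ending with $B$, in which consecutive nodes are joined by bridges of $C$ or by at most three other links, so that the result is a path of blocks and bridges. Its first node is \emph{free}. The \emph{outer part} of a free node is the node itself if it is trivial. Otherwise it is its first block minus the vertex at which this block is attached to the remainder. A middle node is \emph{closed} if all edges of $O$ that leave it are links. We use four rules.

\begin{enumerate}[label=(R\arabic*)]
\item Every edge of $O$ from the outer part of a free node ends in $X+b$. Otherwise it would complete the arrangement to a variant, which drops a bridge of weight $4D+1$ and adds at most four edges of $O$. So a free node with at most one block has a link from its outer part, other than the edge that attaches it. A free node is closed if it is trivial, or if it is regular and attached by a bridge of $C$.

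\item Any $d\ge1$ closed nodes are incident to at least $d+1$ links. Indeed, each has at least two links, and at least two links leave the set. Equality holds only if all these bounds are tight. If $B=\{b\}$, then not all middle nodes are closed.

\item Let a link join two consecutive nodes, and let each of its endpoints be a trivial node or an inner vertex of a node that is a single block. Then the bridge between these nodes is in $O$, since otherwise the link could replace it. In particular, a link between consecutive regular middle nodes, or between a regular node $k$ and $B=\{b\}$, is the bridge itself, and both nodes are trivial.

\item Suppose that node $1$ has at most one block. Let a link go from its outer part to node $j$, where it ends at a trivial node or at an inner vertex of a single block. Then $(j-1,\dots,1,j,\dots,k+1)$ is an arrangement. Node $j-1$ is closed if it is regular. It is also closed if $j=2$, because node $1$ is then free in two ways whose outer parts cover it.
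\end{enumerate}

\begin{lemma}\label{lem:one}
We have $\mu\ge2$. If $B$ is regular and no link ends at $b$, then $\mu\ge3$. If $B=\{b\}$, then $\mu\ge4$; if moreover exactly one link ends at $b$, then $\mu\ge5$.
\end{lemma}
\begin{proof}
Node $1$ is rich or closed, so $\mu\ge2$. For the other claims, we distinguish whether a rich middle node exists. When exactly one link ends at $b$, we call it $e$, and we must find four units of $\mu$ other than $e$.

\medskip\noindent\textbf{Case 1: there is a rich middle node.}
If there are two rich middle nodes, or one with several blocks, their excess is already at least four. So let $J$ be the only rich middle node, with at most one block. Node $1$ has a link, so $\mu\ge3$. Now let $B=\{b\}$. If two links end at $b$, we are done. So suppose for a contradiction that at most one link ends at $b$ and that there is at most one other link.

Assume first that no link joins the outer part of node $1$ to $b$. A regular or trivial node $1$ would have two other links. So node $1$ is $J$, it is a block, and a link goes from its outer part to some node $j\le k$. If $j\ge3$, then node $j-1$ is closed by (R4), and it has a further link other than $e$. If $j=2$, then $J$ is closed, so its second link is $e$, which starts at the end of $J$ facing node $2$. Then $(k,\dots,2,1,k+1)$ is an arrangement, and (R1) gives a further link at node $k$. Both are contradictions.

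Assume next that $e$ starts in the outer part of node $1$. Then $(k,\dots,1,k+1)$ is an arrangement, so node $k$ has a link $e'\ne e$ from its outer part, and $k\ge2$. This is the only link of node $k$, so node $k$ is the block $J$. Node $1$ is regular and has exactly the links $e$ and $e'$. If it is a block, they start at distinct vertices. Hence $(2,\dots,k,1,k+1)$ is an arrangement, and node $2$ is closed. It has two links other than $e$, a contradiction.

\medskip\noindent\textbf{Case 2: all middle nodes are regular.}
Node $1$ is closed. Let $j$ be largest with $1\sim j$. By (R3), $j\ge3$. Node $m=j-1$ is closed by (R4), so there are at least three links. Now let $B=\{b\}$. We find four links as follows.
\begin{itemize}
\item If $1\not\sim m$, then nodes $1$ and $m$ have four links.
\item If $1\sim m$ and $m\ge3$, then node $m-1$ is closed too, and (R2) gives four links.
\item If $1\sim m$ and $m=2$, then nodes $1$ and $2$ are trivial. Let the second link of node $2$ go to node $l$. If $l=3$, then node $3$ is trivial and is the only neighbor in $O$ of nodes $1$ and $2$, which is impossible. So $l\ge4$. The arrangement $(l-1,\dots,3,1,2,l,\dots)$ gives a fourth link at node $l-1$.
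\end{itemize}

It remains to treat the case in which $e$ exists and is one of these four links. Let $e$ start at node $x$, which is one of the free nodes used above. Node $k$ occurs among them only if some link from an earlier node ends at $b$, so $x<k$. Suppose that there are only three links other than $e$.

Let $x=1$. Node $k$ is closed by (R4). Node $1$ has another link, to some node $i\le k$. If node $1$ is a block, choose this link to start at a different vertex than $e$.
\begin{itemize}
\item If $i=2$, then node $1$ is trivial. Repeat the above count for the arrangement $(k,\dots,1,k+1)$, in which $e$ is the last bridge. It yields four links other than $e$.
\item If $3\le i<k$, then the closed nodes $i-1$ and $k$ have three links, none of which is $e$ or the link $1\sim i$.
\item If $i=k\ge3$, then node $k-1$ is closed. So is node $2$, by the arrangement $(2,\dots,k,1,k+1)$. Now (R2) excludes $k=3$ and gives five links for $k\ge4$.
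\end{itemize}
Each case is a contradiction.

Let $x\ge2$. Use $e$ in place of the last bridge in an arrangement in which $x$ is free. This makes node $k$ free. Either it is closed, or it is attached by a link and has a second one by (R1). So nodes $1$ and $k$ each have two links other than $e$. Hence $1\sim k$, node $m=k-1$ is closed, and the three links have at most two endpoints outside nodes $1$ and $k$.

If $x\ne k-1$, then $x=m-1$ is closed, and nodes $x$ and $k-1$ need three such endpoints. If $x=k-1$ and $k\ge4$, the arrangement $(k-2,\dots,1,k,k-1,k+1)$ shows that node $k-2$ is closed, and again three are needed. If $x=2$ and $k=3$, then node $2$ has a link to node $1$ or $3$. By (R3) both nodes on this link are trivial. The other two links then join nodes $1$ and $3$, so a regular trivial node has three links. This final contradiction completes the proof.
\end{proof}

\subsection{Two Foreign Ends}
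\begin{lemma}\label{lem:two}
Suppose that both ends of $C$ are foreign, that $C$ is tight at $a$ and at $b$, and that there is no terminal edge. Then $\mu\ge6$, or $C$ is switchable.
\end{lemma}
\begin{proof}
The rules (R1)--(R4) apply from both sides, and a node is closed if and only if no edge of $O$ leaves $X$ from it. Assume $\mu\le5$.

If $k=1$, then edges of $O$ can leave $X$ only from cut vertices of $J_1$ or from its intermediate blocks. They leave from at least two vertices, so $J_1$ has at least three blocks and excess at least six. Thus $k\ge2$.

\medskip\noindent\textbf{Case 1: there is a rich node.}
A node with several blocks has excess at least four. It would be the only rich node, and a regular node $1$ or $k$ would add two links. So there is no such node.

Suppose that there are two rich nodes. Then there is only one link. So nodes $1$ and $k$ are blocks of excess two, and all other nodes are regular. By Lemma~\ref{lem:node}(a), each of the two blocks is left by an edge of $O$ from an inner vertex, and this edge must be the link. For $k=2$ this contradicts (R3). For $k\ge3$, node $k-1$ is closed and has further links. Hence there is exactly one rich node $J$.

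Suppose that $J$ is neither node $1$ nor node $k$. These two nodes are closed. By (R2) there are exactly three links, $\ex(J)=2$, and $1\sim k$. If node $2$ is regular, it is closed, so it is linked to nodes $1$ and $k$. Then no edge of $O$ leaves these three nodes, which is impossible. So node $2$ is $J$, and by symmetry $k=3$. Each of nodes $1$ and $3$ has exactly one link to $J$. The node $J$ is not trivial, as it would be their only neighbor in $O$. By (R3), both links meet $J$ at ends of the block. Then $\ex(J)\ge3$, a contradiction.

So we may assume that $J$ is node $1$. Take a link from its outer part to a node $j$. The nodes $j-1$ and $k$ are closed, so there are exactly three links and $\ex(J)=2$. If $J$ is trivial, all three links meet it, and it is the only neighbor of node $k$ in $O$. So $J$ is a block, exactly one edge of $O$ leaves it from its ends, and we can choose the link to start at an inner vertex.

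If $j=2$, then by (R3) the bridge is a second link between nodes $1$ and $2$. Both nodes are closed, so two more links leave the pair, which is too many. If $j\ge3$, all three links meet node $j-1$ or node $k$. Hence $j=k$ and $k-1\sim k$. By (R4) from the other side, node $2$ is closed, which forces $k=3$. The third link joins node $2$ to $J$, and by (R3) it meets $J$ at an end. Then all nodes are closed, a contradiction.

\medskip\noindent\textbf{Case 2: all nodes are regular and $1\not\sim k$.}
By (R2), at most four nodes are closed. Nodes $1$ and $k$ have at least four links, so there is at most one other link.

We first show that $1\sim x+1$ and $x\sim k$ cannot both hold. Otherwise nodes $x$ and $x+1$ are closed by (R4). If $x+1<k-1$, the arrangement $(k-1,\dots,x+1,1,\dots,x,k,k+1)$ shows that node $k-1$ is closed. By symmetry, node $2$ is closed. So the nodes $1,2,x,x+1,k-1,k$ are all closed. This forces $k=4$, contrary to (R2).

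Let $j$ be largest with $1\sim j$, and put $m=j-1$. Node $m$ is closed and $m\not\sim k$, so $1\sim m$. If $m\ge3$, then node $m-1$ is also closed and not linked to node $k$. The nodes $1,m-1,m$ then have four links that avoid node $k$, which is too many.

So $m=2$. As in the proof of Lemma~\ref{lem:one}, we have $1\sim2$, $1\sim3$, and $2\sim l$ with $l\ge4$; moreover $l<k$. The symmetric statement holds at node $k$. Only one link avoids nodes $1$ and $k$, so $l=k-1$ and $k\ge5$. The arrangement $(k-2,\dots,3,1,2,k-1,k,k+1)$ makes node $k-2$ free. If $k>5$, this node is closed but has only one link. If $k=5$, then all other nodes are closed, and edges of $O$ can leave $X$ only from the vertex at which node $3$ is attached. Both are impossible.

\medskip\noindent\textbf{Case 3: all nodes are regular and $1\sim k$.}
Nodes $1,2,k-1,k$ are closed, so $k\ge5$. By (R2) there are exactly five links, each of these nodes has two, and no other node is closed.

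If $2\sim k$, then node $3$ is closed. If $2\sim l$ with $4\le l<k$, then the arrangement $(l-1,\dots,2,l,\dots,k,1)$, attached to $a$, shows that node $l-1$ is closed. Both are impossible, so node $2$ is linked to nodes $1$ and $3$. By symmetry and (R3), the links form the path
\[
3,\ 2,\ 1,\ k,\ k-1,\ k-2
\]
on trivial nodes. It is not a cycle, so $k\ge6$. In particular $\bal(C)\ge0$.

The link $1\sim k$ closes the nodes into a cycle. Let $e\in O$ leave $X$ from node $x$, so that $3\le x\le k-2$. We claim that a node $x'\in\{x-1,x+1\}$ in the same range has an edge $e'\in O$ leaving $X$ whose outer endpoint differs from that of $e$. Indeed, each node in $\{4,\dots,k-3\}$ has two distinct neighbors outside $X$ in $O$. If no such node is adjacent to $x$, use that the edges leaving $X$ from nodes $3$ and $k-2$ have distinct endpoints.

Delete the bridge between $x$ and $x'$ from the cycle, and add $e$ and $e'$. The result is a variant of $C$. Hence $C$ is switchable.
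\end{proof}

\subsection{Combining the Ends}
\begin{proof}[Proof of Lemma~\ref{lem:piece}]
All terms in \eqref{eq:chain} are nonnegative, so $\bal(C)\ge-5$. Assume that $C$ is not elementary. Write $\Sigma=\bal(C)+5$. For fairness we need $\Sigma\ge6$. For goodness we also need $\Sigma\ge7$ in the \emph{one-edge case}, in which there is a single terminal edge and its head is a terminal. We first prove~(a).

\medskip\noindent\emph{No end is foreign.}
The end at $a$ accounts for three credits in \eqref{eq:chain}. This is clear if $A$ is nontrivial, or if the first bridge is an edge of $O$ with head $a$. Otherwise the first bridge has tail $a$ and gives two credits. If the next node is rich, Lemma~\ref{lem:node} gives a third.

If the next node is not rich, it is a vertex $u$ of degree two that is not special. The edge with tail $u$ is lighter than the first bridge, so by tightness it ends in $X+b$. It gives the third credit, because it is not the last bridge: otherwise $C$ would be elementary.

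The same argument applies at $b$. The credits used are distinct, since the two edges have different tails and a rich middle node has excess at least two. So $\Sigma\ge6$. In the one-edge case, one terminal has no terminal edge. Its node is nontrivial and gives four credits, so $\Sigma\ge7$.

\medskip\noindent\emph{Only the end at $a$ is foreign} (the opposite case is symmetric).
Let $k=0$. Then $B$ is nontrivial, and an edge of $O$ leaves its first block from a vertex other than the far end of that block. By tightness, this edge ends in a later block of $B$. So $\tm(B)\ge6+1$.

Let $k\ge1$. If $B=\{b\}$, the last bridge is a link. By Lemma~\ref{lem:one}, $\Sigma\ge6$, and $\Sigma\ge4+3$ in the one-edge case. If $B$ is nontrivial, Lemmas~\ref{lem:node} and~\ref{lem:one} give
\begin{itemize}
\item $\Sigma\ge2+4$ if $B$ is rich;
\item $\Sigma\ge2+1+3$ if a link ends at $b$;
\item $\Sigma\ge3+3$ otherwise.
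\end{itemize}
In the one-edge case each bound improves by one. This follows from Lemma~\ref{lem:node}(c) if the terminal edge lies inside $B$, and from its three credits if it does not.

\medskip\noindent\emph{Both ends are foreign.}
If there is no terminal edge, apply Lemma~\ref{lem:two}. Otherwise there is one, say at $a$. It is not counted in $\mu$, and $\mu\ge4$ by Lemma~\ref{lem:one}. So $\Sigma\ge4+2$, and $\Sigma\ge4+3$ in the one-edge case.

\medskip
In all three cases, goodness of the children at $a$ was used only in the one-edge case. This proves~(a).

For (b), let $C$ be tight at $a$ and not fair. If $B$ is nontrivial, the above proof of fairness uses no tightness at $b$. Hence $B=\{b\}$. We must find four credits in \eqref{eq:chain} that do not come from terminal edges at $b$, where terminal edges at $a$ now also contribute their units.
\begin{itemize}
\item If $A$ is nontrivial, then $\tm(A)\ge4$, or $\tm(A)\ge3$ and there is a terminal edge at $a$.
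\item If the first bridge is in $O$ and has head $a$, it gives $3+1$ credits.
\item If the first bridge is in $O$ and has tail $a$, it gives $2+1$ credits. We obtain one more as above, unless the next node is a regular vertex $u$ and the edge with tail $u$ ends at $b$. In that case $k\ge2$, and this edge and the first bridge give $\Sigma\ge5$. If the last bridge is in $O$, it adds at least two. Otherwise replace it by $ub$ and drop the first bridge. By tightness, as in (R1), node $k$ is rich or has a further link. So $\Sigma\ge6$ and $C$ is fair, a contradiction.
\item If the end at $a$ is foreign, then no link ends at $b$, since otherwise Lemma~\ref{lem:one} would give $\Sigma\ge6$. So $\mu\ge4$ provides the four credits.
\end{itemize}
Thus $\bal_a(C)\ge-1$.
\end{proof}

\section{Concluding Remarks}
We have obtained the ratio $\frac76+\eps$ for 2-VCSS on arbitrary graphs. The exponent of the running time grows very quickly with $1/\eps$, and we have made no attempt to reduce it.

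A natural next target is $\frac87$, the ratio that Berman and Karpinski~\cite{BK} obtained for $(1,2)$-TSP. That problem reduces to 2-VCSS, up to an additive constant, by adding two universal vertices to the graph of unit-length edges. We have not reached this target. At a cost of six credits per edge, a hexagon in a chain of blocks can have negative excess, and an ear can lack two credits, whereas Section~\ref{sec:count} recovers only one. We do not know whether the ratio $\frac76$ is tight for our algorithm.

\end{document}
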